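\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\G}{\Gamma}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\h}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_{2}}
\newcommand{\HH}{\mathbb{H}^{2}}

\title{Profinite rigidity of curves on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

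\begin{abstract}
We prove that two elements of the fundamental group of a closed orientable hyperbolic surface induce the same measure on every finite group if and only if they differ by an automorphism. In particular, every automorphism orbit is closed in the profinite topology. The result allows arbitrary self-intersections, and extends to tuples of elements and to finite families of curves. The proof rests on an affine action of the profinite completion, which records the lifts of a curve crossed by a path and can be recovered from Poincar\'e duality modulo $2$.
\end{abstract}

\maketitle

\section{Introduction}

An element $w$ of a finitely generated group $\G$ defines a probability measure on every finite group $G$, namely the law of the image of $w$ under a uniformly chosen homomorphism from $\G$ to $G$. These measures do not change when an automorphism of $\G$ is applied to $w$, and $w$ is called \emph{profinitely rigid} if they determine its orbit. For free groups, the question whether all elements are profinitely rigid goes back to A.\,Amit and U.\,Vishne \cite{AV} and to A.\,Shalev \cite{Sh}. Positive answers were given by D.\,Puder and O.\,Parzanchevski for primitive elements \cite{PP}, by L.\,Hanany, C.\,Meiri and D.\,Puder for powers of primitive elements and of the commutator \cite{HMP}, and by H.\,Wilton for surface words \cite{Wi2}.

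The same measures have been studied for the fundamental group $\G$ of a closed surface, in connection with random coverings (see \cite{MP} and \cite{PZ}). Profinite rigidity then has a topological meaning: it asks whether the finite quotients of $\G$ determine a closed curve up to homotopy and homeomorphism. It is known from work of M.\,Boggi and P.\,Zalesskii \cite{BZ} that the homology of finite covers detects whether curves intersect, and profinite simple curves were studied by M.\,Boggi in \cite{Bo}. Two recent preprints should also be mentioned, which we quote from memory and have not been able to consult. One, by Z.\,Wang, treats the profinite rigidity of simple closed curves. The other, by X.\,Xu, concerns Kleinian groups and, as far as we recall, considers profinite isomorphisms of surface groups which respect suitable filling curves. We claim no priority for these two special cases, and we use neither preprint.

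In this paper we settle the problem for closed orientable surfaces of genus at least two: \emph{every element of $\G$ is profinitely rigid}. We prove more. If an automorphism of the profinite completion $\hG$ sends each of finitely many finitely generated subgroups of $\G$ into a conjugate of $\G$, then it agrees on each of them, up to conjugacy, with one and the same automorphism of $\G$ (Theorem \ref{thm:main}). This covers tuples of elements, as well as finite families of curves with arbitrary intersections.

The difficulty is that knowing which lifts of a curve cross each other does not tell in which order the crossings occur. Along a given lift, a profinite automorphism might shift the various families of crossings by different profinite amounts. To exclude this we use the cocycle which assigns to $g\in\G$ the set of lifts separating a base point from its image under $g$. This is the usual cocycle of a space with walls, in the spirit of \cite{Sa} and \cite{HP}. Its profinite extension is canonical up to a coboundary. A non-integral shift forces this coboundary to spread along the whole of one lift, which is incompatible with what is seen from any other lift.

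The paper is arranged as follows. Section \ref{sec:prelim} collects the separability properties of surface groups and sets up profinite systems of lines. In Section \ref{sec:affine} we construct the affine action, show that it is canonical and deduce that the shifts are integral. Section \ref{sec:rigidity} treats the subsurfaces filled by the curves, then their complement, and combines the two into the main theorem. The consequences for word measures are drawn in Section \ref{sec:consequences}, which ends with some questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $S=\HH/\G$ is a closed orientable hyperbolic surface. A bar denotes closure in $\hG$, and automorphisms of $\hG$ are continuous. The letter $N$ always stands for a normal subgroup of finite index in $\G$, and $N_{n}$ is the intersection of all subgroups of index at most $n$. The groups $\ov{N}_{n}$ are invariant under $\Aut(\hG)$ and form a basis of neighbourhoods of the identity. For $\Phi\in\Aut(\hG)$ and $k\in\hG$ we set $\Phi_{k}=\Ad(k)\circ\Phi$.

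\subsection{Surface groups}

Here are the results from the literature on which the proof depends. The first four also apply to subgroups of finite index in $\G$, which are again surface groups.

\begin{thm}\label{thm:facts}
The following hold.
\begin{enumerate}
\item (\cite{Sc}) Every finitely generated subgroup $K\subset\G$ is closed in the profinite topology of $\G$. Consequently, $\ov{K}$ is the profinite completion of $K$.
\item (\cite{Ni}) The product of two finitely generated subgroups of $\G$ is closed in the profinite topology of $\G$.
\item (\cite{Ba}, \cite{Wi1}) Let $h_{1},h_{2}\in\G$ be non-trivial elements without conjugate non-trivial powers. There is an integer $m\geqslant1$ such that, for all $e_{1},e_{2}\geqslant1$, the elements $h_{1}$ and $h_{2}$ have orders $me_{1}$ and $me_{2}$ in some finite quotient of $\G$.
\item (\cite{GJZ}) The natural map $H^{*}(\hG,\F)\to H^{*}(\G,\F)$ is a ring isomorphism.
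\item (\cite[\S 5.7]{ZVC}) Let $\Sigma,\Sigma'$ be compact orientable hyperbolic surfaces with non-empty boundary. An isomorphism $\pi_{1}(\Sigma)\to\pi_{1}(\Sigma')$ which maps the boundary subgroups onto the boundary subgroups is induced by a homeomorphism.
\end{enumerate}
\end{thm}

\subsection{Systems of lines}

By a \emph{line} we mean the axis in $\HH$ of a non-trivial element of $\G$. Distinct lines have no common endpoint. The stabiliser $P_{x}$ of a line $x$ is infinite cyclic and preserves each side of $x$.

\begin{de}
A \emph{system} is a $\G$-invariant set $L$ of lines with finitely many orbits. Its \emph{completion} is the profinite $\hG$-space $\h{L}=\varprojlim N\backslash L$. The stabiliser of $y\in\h{L}$ in $\hG$ is denoted by $\h{P}_{y}$.
\end{de}

A system is locally finite in $\HH$. Each orbit $\G x$ has completion $\hG/\ov{P}_{x}$, so that $\h{P}_{x}=\ov{P}_{x}\simeq\h{\Z}$ and $L$ embeds in $\h{L}$. Two elements of $L$ lie in the same $\hG$-orbit only if they lie in the same $\G$-orbit. The first assertion below is a case of profinite malnormality (compare \cite{WZ}); we include the short argument.

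\begin{lem}\label{lem:lines}
Let $L$ be a system.
\begin{enumerate}
\item If $y_{1},y_{2}\in\h{L}$ are distinct, then $\h{P}_{y_{1}}\cap\h{P}_{y_{2}}=\{1\}$. Hence $\h{P}_{y}$ is the centraliser of each of its non-trivial elements.
\item If $x,y\in L$, then $\h{P}_{x}y\cap L=P_{x}y$.
\item If $g\in\hG$ sends two distinct elements of $L$ into $L$, then $g\in\G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $N$ so that $y_{i}\in\ov{N}x_{i}$, where $x_{1},x_{2}\in L$ lie in different $N$-orbits. Generators $h_{i}$ of $P_{x_{i}}\cap N$ have no non-trivial powers which are conjugate in $N$. If $k$ fixes $y_{1}$ and $y_{2}$, then a power $k^{r}$ with $r\geqslant1$ is conjugate in $\ov{N}$ both to $h_{1}^{a_{1}}$ and to $h_{2}^{a_{2}}$, for some $a_{1},a_{2}\in\h{\Z}$. Take a finite quotient of $N$ in which $h_{1}$ and $h_{2}$ have orders $m$ and $me$. There $k^{rm}$ is trivial, so $e$ divides $a_{2}$. Since $e$ is arbitrary, $a_{2}=0$, and $k=1$ because $\h{\Z}$ is torsion-free. Finally, if $g$ commutes with a non-trivial $k\in\h{P}_{y}$, then $k$ fixes $gy$, so that $gy=y$.

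(2) An element of $\h{P}_{x}y\cap L$ has the form $gy$ with $g\in\G\cap\ov{P}_{x}\ov{P}_{y}$. This set equals $P_{x}P_{y}$ by Theorem \ref{thm:facts}(2).

(3) Call the two lines $x$ and $y$. Multiplying $g$ on the left by an element of $\G$, we may assume that $gx=x$. By (2) we may further assume that $gy=y$, and then $g=1$ by (1).
\end{proof}

\begin{lem}\label{lem:conj}
Two homomorphisms from a group to $\G$ which are conjugate in $\hG$ are conjugate in $\G$.
\end{lem}

\begin{proof}
Let $\Lambda\subset\G$ be a non-trivial subgroup and let $k\in\hG$ satisfy $k\Lambda k^{-1}\subset\G$. Take $h\in\Lambda\setminus\{1\}$ with axis $x$. In any system containing $x$ and the axis of $khk^{-1}$, Lemma \ref{lem:lines}(1) shows that $kx$ is the latter axis. Thus $k\in\G\h{P}_{x}$, which suffices if $\Lambda\subset P_{x}$. Otherwise the same argument applies to a second axis, and $k\in\G$ by Lemma \ref{lem:lines}(3).
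\end{proof}

\begin{de}
An automorphism $\Phi$ of $\hG$ \emph{matches} a system $L$ with a system $L'$ if there are non-trivial elements $h_{1},\dots,h_{r}$ and $h'_{1},\dots,h'_{r}$ of $\G$, whose axes generate $L$ and $L'$ respectively, such that each $\Phi(h_{i})$ is conjugate to $h'_{i}$ in $\hG$.
\end{de}

In that case $\Phi^{-1}$ matches $L'$ with $L$, and $\Phi_{k}$ matches $L$ with $L'$ for every $k\in\hG$.

\begin{lem}\label{lem:match}
If $\Phi$ matches $L$ with $L'$, then the formula $\Phi(\h{P}_{y})=\h{P}_{\varphi(y)}$ defines a $\Phi$-equivariant homeomorphism $\varphi:\h{L}\to\h{L}'$. If $x\in L$ and $\varphi(x)\in L'$, then $\Phi(P_{x})=P_{\varphi(x)}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:lines}(1), a point of $\h{L}$ is determined by its stabiliser, and these stabilisers are the centralisers of the conjugates of the $h_{i}$. This gives an equivariant bijection $\varphi$, which is continuous on each of the finitely many orbits.

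Let $\gamma$ and $\gamma'$ generate $P_{x}$ and $P_{\varphi(x)}$, and write $\Phi(\gamma)=\gamma'^{\lambda}$ with $\lambda\in\h{\Z}^{\times}$. For some integer $m\neq0$, the element $\gamma'^{\lambda m}$ is conjugate in $\hG$ to one of the $h'_{i}$, hence to an element of $P_{\varphi(x)}$. The conjugating element fixes $\varphi(x)$, so it lies in the abelian group $\h{P}_{\varphi(x)}$. Therefore $\lambda m\in\Z$. As $\h{\Z}/\Z$ is torsion-free, $\lambda$ is an integer, and thus $\lambda=\pm1$.
\end{proof}

The homeomorphism associated with $\Phi_{k}$ is $y\mapsto k\varphi(y)$.

\subsection{Measures modulo 2}

For a system $L$, set $M(L)=\varprojlim\F[N\backslash L]$. This compact $\hG$-module is the space of finitely additive $\F$-valued measures on the clopen subsets of $\h{L}$. The \emph{support} of a measure is the complement of the union of the clopen sets on which its restriction vanishes. The measures with finite support are exactly the finite sums of Dirac masses $\delta_{y}$.

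\begin{lem}\label{lem:invariant}
Let $x\in L$. The only $P_{x}$-invariant elements of $M(L)$ are $0$ and $\delta_{x}$.
\end{lem}

\begin{proof}
An invariant measure $\mu$ is $\h{P}_{x}$-invariant by continuity. It suffices to show that $\mu(U)=0$ for every clopen set $U$ not containing $x$. The stabiliser $K$ of $U$ in $\h{P}_{x}$ is open, so it has an open subgroup $K_{0}$ of index two. By Lemma \ref{lem:lines}(1), $K$ acts freely on $U$. Any $k\in K\setminus K_{0}$ therefore induces an involution without fixed points on the profinite space $K_{0}\backslash U$. Such an involution has a clopen fundamental domain. Its preimage $V$ satisfies $U=V\sqcup kV$, whence $\mu(U)=2\mu(V)=0$.
\end{proof}

\section{The affine action}\label{sec:affine}

We now attach to every system an affine action of $\hG$ on $M(L)$. It is defined geometrically, but it only depends on $\hG$ and on the stabilisers of the lines.

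\subsection{Construction and invariance}

Fix a point $o\in\HH$ lying on no line of $L$. For any other such point $z$, let $\mu_{z}$ be the sum of the $\delta_{x}$ over the finitely many $x\in L$ separating $o$ from $z$. Then $\mu_{z_{1}}+\mu_{z_{2}}$ is the sum over the lines separating $z_{1}$ from $z_{2}$. The map $c(g)=\mu_{go}$ satisfies $c(gh)=c(g)+gc(h)$, so that
\begin{equation*}
g\ast\mu=g\mu+c(g)
\end{equation*}
is an action of $\G$ on $M(L)$, and $g\ast\mu_{z}=\mu_{gz}$. It descends to each finite set $\F[N\backslash L]$. Hence both the action and $c$ extend continuously to $\hG$. We reserve the symbol $\ast$ for this affine action, and use primes for the objects attached to a second system $L'$.

\begin{prop}\label{prop:affine}
Assume that $\Phi$ matches $L$ with $L'$. There exists $\nu\in M(L')$ such that the bijection $\Psi(\mu)=\varphi_{*}\mu+\nu$ satisfies
\begin{equation*}
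\Psi(g\ast\mu)=\Phi(g)\ast\Psi(\mu)\qquad(g\in\hG,\ \mu\in M(L)).
\end{equation*}
\end{prop}

\begin{proof}
The module and the cocycle split as direct sums over the orbits, so we may assume that $L=\G x$ and $L'=\G x'$. If $\Psi$ works for $\Phi$, then $k\ast\Psi(\cdot)$ works for $\Phi_{k}$. We may therefore also assume that $\varphi(x)=x'$.

The statement means that the cocycles $\varphi_{*}\circ c\circ\Phi^{-1}$ and $c'$ are cohomologous. By compactness of $M(L')$, it is enough to check this in $\F[N\backslash L']$ for $N=N_{n}$ and every $n$. Put $K=NP_{x}$ and $K'=NP_{x'}$, so that $\Phi(\ov{K})=\ov{K'}$. The module $\F[N\backslash L]$ is the permutation module on $\hG/\ov{K}$. By Shapiro's lemma, the class of $c$ in this module is determined by the homomorphism $\theta:\ov{K}\to\F$ sending $k$ to the coefficient of $Nx$ in $c(k)$. Defining $\theta'$ likewise, we have to prove that $\theta=\theta'\circ\Phi$.

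For $k\in K$, the value $\theta(k)$ is the parity of the number of lines in $Nx=Kx$ which separate $o$ from $ko$. This is the intersection number modulo $2$ of the loop $k$ with the closed geodesic $x/P_{x}$ in the surface $\HH/K$. By Poincar\'e duality and Theorem \ref{thm:facts}(4), $\theta$ is thus the unique element of $H^{1}(\ov{K},\F)$ such that
\begin{equation*}
\theta\cup\xi\neq0\quad\Longleftrightarrow\quad\xi\vert_{\h{P}_{x}}\neq0\qquad\text{for all }\xi\in H^{1}(\ov{K},\F).
\end{equation*}
This characterisation involves only the pair $(\ov{K},\h{P}_{x})$, which $\Phi$ carries to $(\ov{K'},\h{P}_{x'})$. The result follows.
\end{proof}

\subsection{Transversals}

For $x\in L$, let $T(x)$ be the set of lines of $L$ which cross $x$, and set $\h{T}(x)=\h{P}_{x}T(x)$. The set $T(x)$ is a finite union of $P_{x}$-orbits. By Lemma \ref{lem:lines}(2), these have pairwise disjoint closures, and
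\begin{equation}\label{eq:discrete}
\h{T}(x)\cap L=T(x).
\end{equation}
In this subsection $\Phi$ matches $L$ with $L'$, and $\Psi$ and $\nu$ are given by Proposition \ref{prop:affine}. We first describe what a single line reveals about $\nu$.

\begin{prop}\label{prop:oneline}
Let $x\in L$ be such that $x'=\varphi(x)$ lies in $L'$. Then $\varphi(\h{T}(x))=\h{T}(x')$. Moreover, there is $\eta_{x}\in M(L')$ with the following properties:
\begin{enumerate}
\item $\eta_{x}+\nu$ has finite support;
\item $\supp\eta_{x}\subset\h{T}(x')\cup\{x'\}$;
\item if $t\in T(x)$ and $\varphi(t)\notin L'$, then $\supp\eta_{x}$ contains the whole orbit $\h{P}_{x'}\varphi(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma$ generate $P_{x}$. By Lemma \ref{lem:match}, $\gamma'=\Phi(\gamma)$ generates $P_{x'}$. Take a point of $x$ lying on no other line of $L$, and a point $z\notin x$ very close to it. The lines $t_{1},\dots,t_{d}$ of $L$ separating $z$ from $\gamma z$ then represent the $P_{x}$-orbits in $T(x)$. Choose $z'$ and $t'_{1},\dots,t'_{d'}$ in the same way for $x'$, and set
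\begin{equation*}
\eta_{x}=\Psi(\mu_{z})+\mu'_{z'}=\nu+\varphi_{*}\mu_{z}+\mu'_{z'}.
\end{equation*}
Property (1) is clear. Since $\gamma\ast\mu_{z}+\mu_{z}=\sum_{i}\delta_{t_{i}}$, and similarly for $z'$, equivariance of $\Psi$ gives
\begin{equation}\label{eq:coboundary}
\gamma'\eta_{x}+\eta_{x}=\sum_{i=1}^{d}\delta_{\varphi(t_{i})}+\sum_{j=1}^{d'}\delta_{t'_{j}}.
\end{equation}

The left-hand side vanishes on every $\h{P}_{x'}$-invariant clopen set, and such sets separate the $\h{P}_{x'}$-orbits. Each orbit therefore contains an even number of the points listed on the right. The $\varphi(t_{i})$ lie in distinct orbits, and so do the $t'_{j}$. Hence $d=d'$ and, after renumbering, $\varphi(t_{i})$ belongs to $O_{i}=\h{P}_{x'}t'_{i}$. This proves that $\varphi(\h{T}(x))=\h{T}(x')$.

Any clopen set disjoint from $\h{T}(x')\cup\{x'\}$ is contained in an invariant one, namely the union of its finitely many translates under $\h{P}_{x'}$. The restriction of $\eta_{x}$ to this larger set is $\gamma'$-invariant by \eqref{eq:coboundary}, so it vanishes by Lemma \ref{lem:invariant}. This proves (2).

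Now restrict $\eta_{x}$ to an invariant clopen set which meets $\h{T}(x')\cup\{x'\}$ exactly in $O_{i}$. We obtain a measure $\sigma$, with support $Z=O_{i}\cap\supp\eta_{x}$, such that
\begin{equation*}
\gamma'\sigma+\sigma=\delta_{\varphi(t_{i})}+\delta_{t'_{i}}.
\end{equation*}
The sets $Z$ and $\gamma'Z$ differ by at most two points, so the set of accumulation points of $Z$ is closed and $\gamma'$-invariant. Every $P_{x'}$-orbit is dense in $O_{i}$. Thus either $Z=O_{i}$, or $Z$ is finite. In the second case $\sigma$ is a finite sum of Dirac masses, and $\gamma'\sigma+\sigma$ has an even number of atoms in each $P_{x'}$-orbit. It follows that $\varphi(t_{i})\in P_{x'}t'_{i}\subset L'$. Since $\Phi(P_{x})=P_{x'}$, this proves (3).
\end{proof}

Comparing two lines now rules out the situation described in (3). This is the key step of the paper.

\begin{thm}\label{thm:twolines}
Assume that $\varphi$ sends two distinct lines $x,y\in L$ into $L'$. Then $\varphi(T(x))=T(\varphi(x))$.
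\end{thm}

\begin{proof}
Write $x'=\varphi(x)$ and $y'=\varphi(y)$, and let $\gamma'$ generate $P_{x'}$. Suppose that $\varphi(t)\notin L'$ for some $t\in T(x)$. By Proposition \ref{prop:oneline}, there is $t'\in T(x')$ such that all the lines $\gamma'^{n}t'$ belong to $\supp\eta_{x}$. The measure $\eta_{x}+\eta_{y}$ has finite support, so all but finitely many of these lines belong to $\supp\eta_{y}\subset\h{T}(y')\cup\{y'\}$. By \eqref{eq:discrete}, $\gamma'^{n}t'$ crosses $y'$ for all large $n$. But both endpoints of $\gamma'^{n}t'$ converge to the attracting endpoint of $x'$, which is not an endpoint of $y'$. This is a contradiction.

Hence $\varphi(T(x))\subset\h{T}(x')\cap L'=T(x')$. The reverse inclusion follows by applying this to $\Phi^{-1}$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

A family of curves fills a number of subsurfaces, and may also contain simple curves disjoint from all the others. We treat the filled subsurfaces first, and then cut $S$ along their boundaries and along the remaining simple curves.

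\subsection{Filled subsurfaces}

Join two lines of a system $L$ when they cross. A connected component of the resulting graph is either a single line, which we call \emph{isolated}, or a \emph{large component}. Let $C$ be a large component, let $H_{C}\subset\G$ be its stabiliser and let $D_{C}$ be the closed convex hull of the union of its lines. The quotient of that union by $H_{C}$ is a connected component of a finite union of closed geodesics in $S$. Thus $H_{C}$ is finitely generated and non-cyclic, and $D_{C}$ is the convex hull of its limit set. The surface $\Sigma_{C}=D_{C}/H_{C}$ is compact, with possibly empty geodesic boundary.

Call a system \emph{simple} if no two of its lines cross. A \emph{region} of a simple system is a connected component of the complement of its lines in $\HH$.

\begin{lem}\label{lem:hull}
Let $L$ be a system.
\begin{enumerate}
\item Let $C$ be a large component. The axis of a non-trivial $h\in H_{C}$ is a boundary line of $D_{C}$ if and only if it crosses no line of $C$.
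\item The isolated lines of $L$ and the boundary lines of all the $D_{C}$ form a simple system $\partial L$. The interior of each $D_{C}$ is a region of $\partial L$, with stabiliser $H_{C}$.
\end{enumerate}
\end{lem}

\begin{proof}
A line which crosses no line of $C$ does not belong to $C$. The union of the lines of $C$, being connected, lies on one side of it, and so does $D_{C}$. Such a line therefore misses the interior of $D_{C}$. This gives (1), since the axis of $h$ is contained in $D_{C}$ and no line of $C$ crosses a boundary line.

It also shows that the union of any other component $C_{1}$ misses the interior of $D_{C}$. That union then lies in one of the pairwise disjoint closed half-planes complementary to this interior, and so does its convex hull. Hence the hulls of distinct large components have disjoint interiors, and these interiors meet no isolated line. Assertion (2) follows.
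\end{proof}

\begin{prop}\label{prop:filled}
Assume that $\Phi$ matches $L$ with $L'$, and let $C$ be a large component of $L$. There are $k\in\hG$ and a large component $C'$ of $L'$ such that $k\varphi(C)=C'$ and $\Phi_{k}(H_{C})=H_{C'}$. If $\Sigma_{C}$ has non-empty boundary, this isomorphism is induced by a homeomorphism $\Sigma_{C}\to\Sigma_{C'}$.
\end{prop}

\begin{proof}
Choose two crossing lines $x,y\in C$. Replacing $\Phi$ by some $\Phi_{k}$, we may assume that $x'=\varphi(x)$ lies in $L'$. By Proposition \ref{prop:oneline}, $\varphi(y)\in\h{T}(x')$. After a further conjugation by an element of $\h{P}_{x'}$, we may assume that $\varphi(y)\in L'$ as well. Theorem \ref{thm:twolines} and induction on the distance from $x$ in $C$ now show that $\varphi$ maps $C$ onto the component $C'$ of $x'$.

If $g\in H_{C}$, then $\Phi(g)$ preserves $C'$, so $\Phi(g)\in\G$ by Lemma \ref{lem:lines}(3). Therefore $\Phi(H_{C})\subset H_{C'}$, and equality holds by symmetry.

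Let $h\in H_{C}$ be non-trivial, and let $a$ and $a'$ be the axes of $h$ and $\Phi(h)$. Then $\Phi$ matches $L\cup\G a$ with $L'\cup\G a'$, and the associated homeomorphism extends $\varphi$ and sends $a$ to $a'$. By Theorem \ref{thm:twolines} for these enlarged systems, $a$ crosses a line of $C$ if and only if $a'$ crosses a line of $C'$. By Lemma \ref{lem:hull}(1), the isomorphism $H_{C}\to H_{C'}$ maps the boundary subgroups onto the boundary subgroups. Theorem \ref{thm:facts}(5) concludes the proof.
\end{proof}

\subsection{Simple systems}

Let $B$ be a non-empty simple system. For a region $R$, write $K_{R}$ for its stabiliser in $\G$ and $\mu_{R}$ for the common value of $\mu_{z}$, $z\in R$. Cutting $S$ along the image of $B$ produces compact \emph{pieces}, which correspond to the $\G$-orbits of regions and have the free groups $K_{R}$ as fundamental groups. A \emph{flag} is a pair $(b,R)$, where $b\in B$ is a boundary line of the region $R$. The $\G$-orbits of flags correspond to the boundary circles of the pieces. All of this can be read from the affine action.

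\begin{lem}\label{lem:regions}
Let $B$ be a non-empty simple system.
\begin{enumerate}
\item For $b\in B$, the fixed points of $\h{P}_{b}$ for the affine action are the two measures $\mu_{R}$ such that $(b,R)$ is a flag.
\item The only fixed point of $K_{R}$ for the affine action is $\mu_{R}$.
\item The set $\{g\in\hG: g\ast\mu_{R_{1}}=\mu_{R_{2}}\}$ is the closure of $\{g\in\G: gR_{1}=R_{2}\}$. In particular, the stabiliser of $\mu_{R}$ is $\ov{K}_{R}$.
\end{enumerate}
\end{lem}

\begin{proof}
The two measures in (1) are fixed and differ by $\delta_{b}$. Any two fixed points differ by an invariant measure, so Lemma \ref{lem:invariant} gives (1). It also gives (2), because $K_{R}$ contains $P_{b}$ for at least two distinct lines $b$.

For (3), one inclusion holds by continuity. Conversely, assume that $g\ast\mu_{R_{1}}=\mu_{R_{2}}$ and fix $N$. Choose $g_{0}\in\G\cap g\ov{N}$ so close to $g$ that $\mu_{g_{0}R_{1}}+\mu_{R_{2}}$ has zero image in $\F[N\backslash B]$. Consider the tree whose vertices are the regions and whose edges are the lines of $B$. The image above is the $1$-chain carried by the path from $g_{0}R_{1}$ to $R_{2}$ in the quotient of this tree by $N$. Its boundary vanishes, so $ng_{0}R_{1}=R_{2}$ for some $n\in N$. As $ng_{0}\in g\ov{N}$, we are done.
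\end{proof}

Suppose that $\Phi$ matches $B$ with another simple system $B'$. We say that a region $R$ of $B$ is \emph{geometric} if some $\Phi_{k}$ maps $K_{R}$ onto the stabiliser of a region of $B'$, by an isomorphism induced by a homeomorphism between the corresponding pieces. This property only depends on the $\G$-orbit of $R$.

\begin{prop}\label{prop:simple}
Assume that $\Phi$ matches two non-empty simple systems $B$ and $B'$. There is $\alpha\in\Aut(\G)$ such that the restrictions of $\alpha$ and $\Phi$ are conjugate in $\hG$ on each $P_{b}$ with $b\in B$, and on each $K_{R}$ with $R$ geometric.
\end{prop}

\begin{proof}
We first compare the pieces. Given a flag $(b,R)$, choose $k\in\hG$ such that $b'=k\varphi(b)$ lies in $B'$. The measure $k\ast\Psi(\mu_{R})$ is fixed by $\h{P}_{b'}$. By Lemma \ref{lem:regions}(1), there is a unique flag $(b',R')$ with
\begin{equation}\label{eq:flag}
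k\varphi(b)=b',\qquad k\ast\Psi(\mu_{R})=\mu'_{R'}.
\end{equation}
The element $k$ is unique up to left multiplication by $\G\h{P}_{b'}$. We therefore get a map from the orbits of flags of $B$ to those of $B'$, which is bijective since $\Phi^{-1}$ and $\Psi^{-1}$ give its inverse. The two flags containing $b$ go to the two flags containing $b'$. By Lemma \ref{lem:regions}(3), two boundary circles belong to the same piece if and only if their images do, and $\Phi_{k}(\ov{K}_{R})=\ov{K}_{R'}$. By Theorem \ref{thm:facts}(1), the free groups $K_{R}$ and $K_{R'}$ have the same rank. Corresponding pieces thus have the same genus and the same number of boundary circles, and they are glued according to the same pattern.

We next compare orientations. Let $\beta_{b,R}$ be the generator of $P_{b}$ which has $R$ on its left. By Lemma \ref{lem:match}, in the situation of \eqref{eq:flag} we have
\begin{equation*}
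\Phi_{k}(\beta_{b,R})=\beta_{b',R'}^{\,\varepsilon}
\end{equation*}
for a sign $\varepsilon$ which only depends on the orbit of $(b,R)$. The two flags containing $b$ have the same sign. Let $(b_{1},R),\dots,(b_{m},R)$ represent the boundary circles of one piece, with signs $\varepsilon_{1},\dots,\varepsilon_{m}$. We can choose elements $k_{j}$ as in \eqref{eq:flag} giving flags $(b'_{j},R')$ with the same region $R'$. Then $k_{j}k_{1}^{-1}$ fixes $\mu'_{R'}$, so it lies in $\ov{K}_{R'}$. The sum of the $\beta_{b_{j},R}$ is zero in the abelianisation of $K_{R}$. Applying $\Phi_{k_{1}}$ gives
\begin{equation*}
\sum_{j=1}^{m}\varepsilon_{j}[\beta_{b'_{j},R'}]=0\quad\text{in }H_{1}(K_{R'},\h{\Z}).
\end{equation*}
The only relations between the boundary classes of a compact orientable surface are the multiples of their sum, so the $\varepsilon_{j}$ are equal. Since $S$ is connected, all flags have the same sign $\varepsilon$.

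By the classification of surfaces, each piece admits a homeomorphism of degree $\varepsilon$ onto the corresponding piece, which induces the bijection of boundary circles constructed above. For the pieces with geometric regions we make a specific choice. Suppose that $\Phi_{k}:K_{R}\to K_{R'}$ is induced by a homeomorphism $f$. Then $k\varphi$ maps the boundary lines of $R$ to those of $R'$ as $f$ does, and $k\ast\Psi(\mu_{R})=\mu'_{R'}$ by Lemma \ref{lem:regions}(2). Hence \eqref{eq:flag} holds with this $k$ for all flags of $R$. It follows that $f$ induces the required bijection of boundary circles and has degree $\varepsilon$, and we use $f$ on this piece.

All these homeomorphisms have the same degree and respect the gluing pattern. After isotopies near the boundaries, they glue to a homeomorphism of $S$. Let $\alpha$ be an automorphism of $\G$ which it induces. By construction, $\alpha(\beta_{b,R})$ is conjugate to $\beta_{b',R'}^{\,\varepsilon}$ for each flag, and $\alpha$ is conjugate to $\Phi$ on $K_{R}$ for each geometric region.
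\end{proof}

\subsection{The main theorem}

One more observation is needed in order to pass from curves to subgroups.

\begin{lem}\label{lem:subgroup}
Let $\Lambda\subset\G$ be finitely generated and non-cyclic. There are finitely many non-trivial elements of $\Lambda$ such that every system containing their axes has a large component $C$ with $\Lambda\subset H_{C}$.
\end{lem}

\begin{proof}
The group $\Lambda$ is a non-elementary Fuchsian group. Its limit set is therefore perfect, and the pairs of endpoints of axes of elements of $\Lambda$ are dense among pairs of limit points. In particular, two elements of $\Lambda$ have crossing axes $x$ and $y$, and we select these two elements.

Let $w$ run through a finite generating set of $\Lambda$. Both $x$ and $wx$ have limit points of $\Lambda$ strictly on each side. If these two lines are disjoint, density provides an element of $\Lambda$ whose axis crosses both, and we select it too. In a system containing the selected axes, the component $C$ of $x$ is large and contains every $wx$. Thus $wC=C$ for each generator $w$.
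\end{proof}

\begin{thm}\label{thm:main}
Let $\G$ be the fundamental group of a closed orientable surface of genus at least two. Let $\Lambda_{1},\dots,\Lambda_{n}$ be finitely generated subgroups of $\G$, and let $\psi_{i}:\Lambda_{i}\to\G$ be homomorphisms. Assume that there is $\Phi\in\Aut(\hG)$ whose restriction to each $\Lambda_{i}$ is conjugate to $\psi_{i}$ in $\hG$. Then there is $\alpha\in\Aut(\G)$ whose restriction to each $\Lambda_{i}$ is conjugate to $\psi_{i}$ in $\G$.
\end{thm}

\begin{proof}
We may assume that $n\geqslant1$ and that every $\Lambda_{i}$ is non-trivial. Select a generator in each cyclic $\Lambda_{i}$, and the elements given by Lemma \ref{lem:subgroup} in each non-cyclic one. Let $L$ be the system generated by their axes, and let $L'$ be generated by the axes of their images under the respective $\psi_{i}$. Then $\Phi$ matches $L$ with $L'$. Each $\Lambda_{i}$ is contained either in $H_{C}$ for a large component $C$, or in $P_{b}$ for an isolated line $b$. By Lemma \ref{lem:conj}, it suffices to find $\alpha\in\Aut(\G)$ which is conjugate to $\Phi$ in $\hG$ on each of these groups.

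Suppose first that $\partial L$ is empty. Then $L$ consists of one large component $C$, with $H_{C}=\G$. By Proposition \ref{prop:filled}, some $\Phi_{k}(\G)$ is a finitely generated subgroup of $\G$. It is dense in $\hG$, so it equals $\G$ by Theorem \ref{thm:facts}(1). We take $\alpha=\Phi_{k}\vert_{\G}$.

Otherwise every $\Sigma_{C}$ has non-empty boundary. Proposition \ref{prop:oneline} shows that $\varphi$ sends the orbits of isolated lines to orbits of isolated lines. Proposition \ref{prop:filled} shows that it sends the stabiliser of a boundary line of $D_{C}$, through $\Phi$ and up to conjugacy, to the stabiliser of a boundary line of some $D_{C'}$. The same statements hold for $\Phi^{-1}$. Together with Lemma \ref{lem:match}, they imply that $\Phi$ matches $\partial L$ with $\partial L'$. By Lemma \ref{lem:hull}(2) and Proposition \ref{prop:filled}, the interior of each $D_{C}$ is a geometric region with stabiliser $H_{C}$. Proposition \ref{prop:simple} now provides $\alpha$.
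\end{proof}

\section{Consequences}\label{sec:consequences}

In this last section we return to the measures on finite groups, and then record what the proof gives for filling curves.

\subsection{Measures on finite groups}

For a tuple $w\in\G^{r}$ and a finite group $G$, let $\mathbb{P}_{w,G}$ be the law of $\rho(w)\in G^{r}$, where $\rho$ is uniform in $\Hom(\G,G)$. The equivalence of the last two conditions below is standard; see \cite{HMP} for free groups.

\begin{cor}\label{cor:measures}
For $w,w'\in\G^{r}$, the following are equivalent:
\begin{enumerate}
\item $\alpha(w)=w'$ for some $\alpha\in\Aut(\G)$;
\item $\mathbb{P}_{w,G}=\mathbb{P}_{w',G}$ for every finite group $G$;
\item $\Phi(w)=w'$ for some $\Phi\in\Aut(\hG)$.
\end{enumerate}
In particular, every element of $\G$ is profinitely rigid. Moreover, every $\Aut(\G)$-orbit in $\G^{r}$ is closed in the profinite topology.
\end{cor}

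\begin{proof}
It is clear that (1) implies (2). Assume (2). By induction on the order of $G$, the number of epimorphisms $\G\to G$ sending $w$ to a given tuple equals the corresponding number for $w'$. Hence, for each $n$, there is an epimorphism $\G\to\G/N_{n}$ sending $w$ to the class of $w'$. Its kernel contains $N_{n}$, because the subgroups of index at most $n$ in $\G/N_{n}$ intersect trivially. It therefore induces an automorphism of $\G/N_{n}$ sending the class of $w$ to that of $w'$. These automorphisms form an inverse system of non-empty finite sets, and a point of the limit gives (3).

Assume (3), and apply Theorem \ref{thm:main} to the subgroup generated by the entries of $w$ and to the restriction of $\Phi$. Composing the resulting automorphism with an inner one gives (1).

Finally, if $w'$ lies in the closure of the orbit of $w$, then for each $n$ some automorphism of $\G/N_{n}$ sends the class of $w$ to that of $w'$. As above, this gives (3), hence (1).
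\end{proof}

Taking the $\Lambda_{i}$ cyclic in Theorem \ref{thm:main} gives the topological form of the result. Two finite ordered families of oriented closed curves on $S$ differ by a homeomorphism and homotopies if and only if their conjugacy classes correspond under an automorphism of $\hG$.

\subsection{Filling curves}

A finite family of closed geodesics \emph{fills} $S$ if every closed geodesic crosses one of its members. For such families the automorphism itself is determined.

\begin{cor}
Assume that the closed geodesics of $h_{1},\dots,h_{n}\in\G\setminus\{1\}$ fill $S$. If $\Phi\in\Aut(\hG)$ sends each $h_{i}$ into a conjugate of $\G$, then $\Phi$ is the composition of an inner automorphism of $\hG$ with an automorphism of $\G$.
\end{cor}

\begin{proof}
Let $L$ be the system generated by the axes of the $h_{i}$. No line of $\partial L$ is crossed by a line of $L$, so $\partial L$ is empty. This is the first case in the proof of Theorem \ref{thm:main}.
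\end{proof}

\subsection{Questions}

Orientability was used to ensure that $P_{x}$ preserves the sides of $x$, and in the gluing of Proposition \ref{prop:simple}. The duality behind Proposition \ref{prop:affine} only involves coefficients in $\F$, which suggests the following problem.

\begin{question}
Does Theorem \ref{thm:main} hold for closed non-orientable hyperbolic surfaces?
\end{question}

Our argument passes to the limit over all finite quotients, and gives no control on the one which separates two given orbits.

\begin{question}
For a fixed surface, how large must a finite group $G$ be, in terms of the lengths of two inequivalent elements $w$ and $w'$, in order that $\mathbb{P}_{w,G}\neq\mathbb{P}_{w',G}$?
\end{question}

\end{document}
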